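\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,url}

\newcommand{\rack}{\vartriangleright}
\newcommand{\fsub}{f_{\mathrm{sub}}}
\newcommand{\fconj}{f_{\mathrm{conj}}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\half}[1]{\lfloor #1/2\rfloor}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\begin{document}

\title{Enumerating permutation groups and operator groups of racks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A permutation group of degree $n$ is a subgroup of the symmetric group $S_n$. It is an operator group if it is generated by the right multiplications of a rack on the $n$ points.

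This paper gives asymptotic formulae, with exponentially small relative error, for the number of subgroups of $S_n$ and for the number of their conjugacy classes. It describes almost all subgroups explicitly and proves a central limit theorem for their orders, answering a question of Erd\H{o}s and Tur\'an. The probability that a subgroup is nilpotent tends to $1$ for even $n$ and to $0$ for odd $n$. An asymptotic formula for the number of operator groups of racks, quandles and kei is also obtained. The main tool shows that, in any family of epimorphisms onto a fixed group, many members have abelian image on a common subgroup of bounded index.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Three definitions are needed to state the results.

\begin{definition}
A transitive permutation group $T$ is \emph{basic} if it is permutation isomorphic to one of the six groups below. We write $\widehat T$ for the normaliser of $T$ in its symmetric group.
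\[
\begin{array}{c|cccccc}
T&1&C_2&S_3&V_4&D_8&E\\\hline
\text{degree }t&1&2&3&4&4&8\\
|T'|&1&1&3&1&2&2\\
|\widehat T|&1&2&6&24&8&384\\
|\widehat T:T|&1&1&1&6&1&12
\end{array}
\]
Here $V_4$ is the Klein four group. The group $E\leq C_2\wr S_4$ is generated by $V_4\leq S_4$ and the elements of even weight in the base group; it is extraspecial of order $32$. In each case $T/T'$ is elementary abelian of order $2^{\half t}$.
\end{definition}

\begin{definition}
Let $X$ be a set of $n$ points. A \emph{frame} on $X$ is a direct product $D$ of basic groups acting on the parts of a partition of $X$, where at most one part has odd size. So $D/D'\cong\F_2^{\half n}$. A group $G$ is \emph{standard}, with frame $D$, if $D'\leq G\leq D$ and $G$ has the same transitive constituents as~$D$.
\end{definition}

\begin{definition}
A \emph{rack} on $X$ is a binary operation $\rack$ for which each map $f_y:x\mapsto x\rack y$ is an automorphism. It is a \emph{quandle} if each $f_y$ fixes $y$, and a \emph{kei} if also each $f_y^2=1$. Its \emph{operator group} is $\langle f_y:y\in X\rangle\leq\Sym(X)$.
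\end{definition}

For example, $n/2$ disjoint transpositions generate a frame. The standard groups with this frame are the binary linear codes of length $n/2$ in which no coordinate vanishes identically. These already give $2^{n^2/16+O(1)}$ subgroups of~$S_n$.

Blackburn~\cite{Blackburn} proved that there are $2^{\Theta(n^2)}$ racks of order $n$. His upper bound comes from choosing an operator group first, and then a rack with that group. He observed that some permutation groups are not operator groups, but bounded the number of choices by the number of all subgroups of $S_n$. Vojt\v{e}chovsk\'y and Yang~\cite{VY} made this method into an algorithm that runs over the conjugacy classes of subgroups of $S_n$, and asked which subgroups occur. We determine all three quantities asymptotically: subgroups, conjugacy classes of subgroups, and operator groups. The first has a longer history. Erd\H{o}s and Tur\'an asked for an asymptotic formula for the number of subgroups of $S_n$, and for a statistical theorem on their orders; see~\cite{Bloom}.

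Let $\fsub(n)$ be the number of subgroups of $S_n$, and $\fconj(n)$ the number of their conjugacy classes. Let $\Gamma_r$ be the number of subspaces of $\F_2^r$, and put $g(n)=\Gamma_{\half n}$. Define $a_n$, $b_n$ and $c_n$ by
\begin{align*}
\sum a_nz^n&=\Bigl(1+z+\frac{z^3}{6}\Bigr)\exp\Bigl(\frac{z^2}{2}+\frac{z^4}{6}+\frac{z^8}{384}\Bigr),\\
\sum b_nz^n&=(1+z+z^3)\exp\Bigl(z^2+\frac{7z^4}{6}+\frac{z^8}{12}\Bigr),\\
\sum c_nz^n&=\Bigl(1+z+\frac{z^3}{6}\Bigr)\exp\Bigl(\frac{z^2}{2}+\frac{z^4}{24}\Bigr).
\end{align*}

\begin{theorem}
\label{thm:main}
As $n\to\infty$,
\[
\fsub(n)=\bigl(1+O(2^{-n/5})\bigr)\,n!\,a_n\,g(n),\qquad
\fconj(n)=\bigl(1+O(2^{-n/5})\bigr)\,b_n\,g(n).
\]
In both counts, the proportion of groups that are not standard is $O(2^{-n/5})$.
\end{theorem}

Logarithms are to base $2$ throughout.

\begin{corollary}
\label{cor:random}
Put $r=\half n$ and $\nu=(48n)^{1/4}$. Let $G$ be a uniformly random subgroup of $S_n$.
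\begin{itemize}
\item[(i)] Let $\theta_r=\prod_{i\geq1}(1-2^{-i})^{-1}\sum_{k\in\mathbb Z}2^{-(k-r/2)^2}$, which depends only on the parity of $r$. Let $\omega_n=1$ for even $n$, and $\omega_n=\nu^{3/2}/6$ for odd $n$. Then
\[
\fsub(n)\sim\frac{\theta_r\omega_n}{\sqrt2}\;2^{r^2/4}\Bigl(\frac{n^7}{48e^7}\Bigr)^{n/8}\exp\Bigl(\frac{\nu^2}{6}+\frac{\nu}{2}-\frac43\Bigr).
\]
\item[(ii)] The random variable
\[
\frac{\log|G|-\bigl(3n/8+\nu^2/24-\nu/8\bigr)}{\nu/\sqrt{24}}
\]
converges in distribution to a standard normal variable.
\item[(iii)] For even $n$, the group $G$ is a $2$-group with probability $1-O(2^{-n/5})$. For odd $n$, it is nilpotent with probability $(6+o(1))/\nu$.
\end{itemize}
\end{corollary}

\begin{theorem}
\label{thm:operator}
The number of subgroups of $S_n$ that are operator groups of racks is $(1+o(1))\,n!\,c_n\,g(n)$. The same formula holds for quandles and for kei. Almost all of these groups are standard and have no constituent $D_8$ or~$E$.
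\end{theorem}

In particular $\log\fsub(n)=\frac1{16}n^2+\frac78n\log n+O(n)$, and the proportion of subgroups that are operator groups is $n^{-n/8}2^{O(n)}$.

Pyber~\cite{Pyber} proved that $2^{(1/16+o(1))n^2}\leq\fsub(n)\leq24^{(1/6+o(1))n^2}$, and conjectured that the lower bound is the truth. Roney-Dougal and Tracey~\cite{RDT} proved this conjecture. Their bounds, the best earlier ones known to us, are
\[
2^{n^2/16+\alpha n\log n}\leq\fsub(n)\leq2^{n^2/16+\beta n^{3/2}}
\]
for positive constants $\alpha$ and $\beta$. They also disproved Kantor's conjecture that almost all subgroups of $S_n$ are nilpotent, by showing that the proportion stays away from $1$ when $n\equiv3\pmod4$. Corollary~\ref{cor:random}(iii) shows that the conjecture is nevertheless true along even $n$. Our proofs do not use the results of~\cite{RDT}.

For abstract groups, Su and Xia~\cite{SuXia} and Li and Qiao~\cite{LiQiao} have recently shown that almost all finite groups are $2$-groups of class two. For racks, Ashford and Riordan~\cite{AR} proved that the number of order $n$ is $2^{(1/4+o(1))n^2}$, and Saki and Faghihi~\cite{SF} proved that in almost all of them every orbit has length at most two. Theorem~\ref{thm:operator} differs from these results in counting each operator group once, however many racks give rise to it.

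Section~\ref{sec:structure} bounds the number of ways of attaching a short orbit to a given group; its central result is Lemma~\ref{lem:abelian}. Section~\ref{sec:lower} counts standard groups, which gives the lower bounds in Theorem~\ref{thm:main}. Section~\ref{sec:upper} proves the upper bounds by repeatedly deleting atypical sets of points, in the manner of Kleitman and Rothschild~\cite{KR}. The classification of finite simple groups is used only to deal with long orbits. Corollary~\ref{cor:random} and Theorem~\ref{thm:operator} are deduced in Section~\ref{sec:applications}.

\section{The structure of a subdirect product}
\label{sec:structure}

We write $G^{\ab}$ for $G/G'$, and $G^\Delta$ for the group induced by $G$ on an invariant set $\Delta$. Every subgroup of $S_n$, and hence every section, can be generated by $n$ elements~\cite{Jerrum}. A permutation group is \emph{$\ell$-bounded} if its orbits have length at most $\ell$. An $\ell$-bounded group of degree $n$ has order at most $\ell^n$ and exponent dividing $\ell!$.

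A \emph{subdirect product} of $H$ and $T$ is a subgroup $G\leq H\times T$ that projects onto both factors. Identify $T$ with $1\times T$, and put $N=G\cap T$. By Goursat's lemma, $N$ is normal in $T$ and
\[
G=\{(h,x):\varphi(h)=xN\}
\]
for a unique epimorphism $\varphi:H\to T/N$. If $N_0=G'\cap T$, then $N/N_0$ is central in $T/N_0$ and
\begin{equation}
\label{eq:ab}
|G^{\ab}|=|H^{\ab}|\,|N:N_0|.
\end{equation}

\begin{definition}
Let $\Delta$ be an invariant set for $G\leq\Sym(X)$. Regard $G$ as a subdirect product of $H=G^{X\setminus\Delta}$ and $T=G^\Delta$. The \emph{link} of $\Delta$ is the group $T/N$. A group is \emph{$t$-deficient} if its centre has no elementary abelian subgroup of order $2^{\half t}$. The set $\Delta$ is \emph{deficient} if its link is $|\Delta|$-deficient.
\end{definition}

The basic groups arise from a theorem of Kov\'acs and Praeger~\cite{KP}, which we need only for $p$-groups.

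\begin{theorem}
\label{thm:KP}
Let $P$ be a $p$-group of permutations moving exactly $m$ points. Then $|P^{\ab}|\leq p^{m/p}$. If $p=2$ and equality holds, then $P$ is the direct product of its transitive constituents, and each non-trivial constituent is $C_2$, $C_4$, $V_4$, $D_8$ or $E$, of degree $2$, $4$, $4$, $4$ or $8$ respectively.
\end{theorem}

\begin{lemma}
\label{lem:section}
If $S_t$ has an abelian section of order $\prod_pp^{k_p}$, then $\sum_ppk_p\leq t$.
\end{lemma}
\begin{proof}
Let $A/N$ be the section, and choose $R\leq A$ minimal with $RN=A$. Then $R\cap N\leq\Phi(R)$, so $R$ is nilpotent. Inside an orbit $\Delta$ of $R$, the orbits of the Sylow $p$-subgroup $R_p$ are equivalent, and their length is the $p$-part of $|\Delta|$. Keep one of them from each $\Delta$ of length divisible by $p$. This gives a faithful action of $R_p$, of degree $t_p$ say. A sum of integers greater than $1$ is at most their product, so $\sum_pt_p\leq t$. Theorem~\ref{thm:KP} gives $pk_p\leq t_p$.
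\end{proof}

We record two facts about basic groups. First, $\widehat T/T$ acts faithfully on $T^{\ab}$. Only $E$ needs comment. Its normaliser is $C_2\wr S_4$, the centraliser of its central involution. A point stabiliser in $E$ fixes just two points, so the centraliser of $E$ in $S_8$ is $Z(E)$. An automorphism of an extraspecial group that is trivial on the abelianisation is inner, and the fact follows. Second, if $T$ is $D_8$ or $E$, then the centraliser in $T$ of a point stabiliser $T_\alpha$ is $T_\alpha Z(T)$, which is a proper normal subgroup.

\begin{lemma}
\label{lem:basic}
Let $T$ be transitive of degree $t$, and let $N$ be normal in $T$. If $T/N$ is not $t$-deficient, then $T$ is basic and $N=T'$.
\end{lemma}
\begin{proof}
We may assume $t\geq2$. Let $A/N$ be a central elementary abelian subgroup of $T/N$ of order $2^{\half t}$. It suffices to show that $T$ is basic and $A=T$.

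Let $P$ be a Sylow $2$-subgroup of $A$, so $P/(P\cap N)\cong A/N$. By Theorem~\ref{thm:KP}, the group $P$ fixes at most one point, $P\cap N=P'=\Phi(P)$, and $P$ is the direct product of its transitive constituents $P_i$. Each non-trivial $P_i$ is $C_2$, $V_4$, $D_8$ or $E$. A theorem of Tate~\cite[IV.4.7]{Huppert} says that a normal subgroup meeting a Sylow $p$-subgroup inside its Frattini subgroup has a normal $p$-complement. So $N$ has a normal $2$-complement $O$. Then $O$ is normal in $T$, and $A=OP$.

Suppose $O=1$. Then $P=A$ is normal in $T$, so $T$ permutes the factors $P_i$ transitively. Since $T$ centralises $P^{\ab}=\prod_iP_i^{\ab}$, there is only one factor. Thus $P$ is basic, and $T=P$ because $\widehat P/P$ is faithful on $P^{\ab}$.

Suppose $O\neq1$. Let $\Omega$ be a block for $T$ of odd size greater than $1$. It does not lie inside an orbit of $P$, since blocks of transitive $2$-groups have $2$-power size. So each $P_i$ fixes a point of $\Omega$, and therefore stabilises $\Omega$. Hence $\Omega$ is a union of orbits of $P$, and contains the unique fixed point of $P$. The same holds for every translate of $\Omega$, so $\Omega$ is the whole set.

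The orbits of $O$ are such blocks. It follows that $t$ is odd and $T$ is primitive. As $O$ has odd order it is soluble, so $T$ is an affine group, and each of its involutions moves at least $2t/3$ points. But $P$ contains an involution moving at most four points, so $t$ is $3$ or $5$. The Sylow $2$-subgroups of $\mathrm{AGL}_1(5)$ are cyclic, which excludes $t=5$. So $T=A=S_3$.
\end{proof}

The next lemma reduces the counting of epimorphisms to an abelian problem.

\begin{lemma}
\label{lem:abelian}
For every finite group $Q$ and every $\epsilon>0$ there is an integer $B$ with the following property. Let $H$ be a finite group, and let $\mathcal S$ be a set of epimorphisms $H\to Q$. Then $H$ has a normal subgroup $L$ of index at most $B$ such that $\varphi(L)$ is abelian for at least $\frac12|H|^{-\epsilon}|\mathcal S|$ of the maps $\varphi\in\mathcal S$.
\end{lemma}
\begin{proof}
Assume that $\mathcal S$ is non-empty. Put $q=|Q|$, $j=\lceil q/\epsilon\rceil$ and $B=q^{2qj^2}$. Choose $\varphi,\varphi_1,\varphi_2,\ldots$ independently and uniformly from $\mathcal S$. Let $K_a=\bigcap_{i\leq a}\ker\varphi_i$, with $K_0=H$. The chain
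\[
\varphi(K_0)\geq\varphi(K_j)\geq\varphi(K_{2j})\geq\cdots
\]
has fewer than $q$ strict inclusions. Averaging over its first $2qj$ steps, we find $a$ with $a+j\leq2qj^2$ and
\[
\Pr\bigl(\varphi(K_a)\neq\varphi(K_{a+j})\bigr)\leq1/(2j).
\]

Put $K=K_a$. For $1\leq i\leq j$ put $\psi_i=\varphi_{a+i}$ and $J_i=K\cap\bigcap_{k\neq i}\ker\psi_k$. By symmetry, $\psi_i(J_i)\neq\psi_i(K)$ has the same probability as $\varphi(K_{a+j-1})\neq\varphi(K_a)$, which is at most $1/(2j)$. So we may fix $\varphi_1,\ldots,\varphi_a$, and with them $K$, in such a way that at least half of all tuples $(\psi_1,\ldots,\psi_j)\in\mathcal S^j$ satisfy
\begin{equation}
\label{eq:good}
\psi_i(J_i)=\psi_i(K)\quad\text{for all }i.
\end{equation}

Take such a tuple. For each irreducible complex representation $\rho$ of $Q$, choose an irreducible constituent $\tau_\rho$ of the representation $\rho\psi_1\otimes\cdots\otimes\rho\psi_j$ of~$H$. Define
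\[
L=K\cap\bigcap_\rho\ker\tau_\rho.
\]
This normal subgroup contains $K_{a+j}$, so its index is at most $B$.

We claim that every $\psi_i(L)$ is abelian. The normal subgroup $L\cap J_i$ acts on the tensor product through the $i$th factor only, and it acts trivially on $\tau_\rho$. So it fixes a non-zero vector of $\rho\psi_i$. Since $\rho\psi_i$ is irreducible, $L\cap J_i$ lies in its kernel. This holds for all $\rho$, so $\psi_i(L\cap J_i)=1$. As $[L,J_i]\leq L\cap J_i$, the group $\psi_i(L)$ centralises $\psi_i(J_i)$. By~\eqref{eq:good} the latter group contains $\psi_i(L)$, which proves the claim.

The group $H$ has at most $|H|$ irreducible representations, so at most $|H|^q$ subgroups $L$ arise. One of them therefore arises from at least $|\mathcal S|^j/(2|H|^q)$ tuples. If $s$ members of $\mathcal S$ have abelian image on this $L$, then $s^j\geq|\mathcal S|^j/(2|H|^q)$. The lemma follows on taking $j$th roots.
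\end{proof}

We draw two consequences. The first shows that the number of ways of attaching $T$, and the resulting growth of the abelianisation in~\eqref{eq:ab}, are governed by complementary parts of a single abelian section of $T$.

\begin{lemma}
\label{lem:stable}
Given $\ell$ and $\eta>0$, there are $\epsilon>0$ and $B$ such that the following holds for all large $n$. Let $H$ be an $\ell$-bounded group of degree at most $n$ with
\begin{equation}
\label{eq:stable}
|L^{\ab}|\leq2^{\epsilon n}|H^{\ab}|\quad\text{whenever }L\leq H\text{ and }|H:L|\leq B.
\end{equation}
Let $T$ have degree at most $\ell$, and let $N_0\leq N\leq Z$ be normal subgroups of $T$ with $Z/N_0=Z(T/N_0)$. Then at most $2^{\eta n}|\Hom(H,Z/N)|$ subdirect products $G\leq H\times T$ satisfy $G\cap T=N$ and $G'\cap T=N_0$.
\end{lemma}
\begin{proof}
First fix a finite group $Q$, and take $B$ from Lemma~\ref{lem:abelian}. We claim that the epimorphisms $H\to Q$ induce at most
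\begin{equation}
\label{eq:few}
2\ell^{\epsilon n}\,|Q|^{\epsilon n+\log B}\,|\Aut(Q/Z(Q))|
\end{equation}
distinct maps $H\to Q/Z(Q)$. Let $\mathcal S$ contain one epimorphism for each induced map, and let $L$ be given by Lemma~\ref{lem:abelian}. By~\eqref{eq:stable},
\[
|H':L'|=|H:L|\,|L^{\ab}|/|H^{\ab}|\leq B2^{\epsilon n}.
\]
If $\varphi(L)$ is abelian then $\varphi$ is trivial on $L'$, so there are at most $|Q|^{\epsilon n+\log B}$ possibilities for the restriction of $\varphi$ to $H'$. This restriction determines
\[
\varphi^{-1}(Z(Q))=\{h\in H:\varphi([h,x])=1\text{ for all }x\in H\},
\]
and so determines the induced map up to an automorphism of $Q/Z(Q)$. The claim follows.

Now fix an embedding of $N/N_0$ in a direct power $C$ of $\mathbb Z/\ell!\mathbb Z$. Let $P$ be the central product of $T/N_0$ and $C$, with $N/N_0$ amalgamated. Then $P/C\cong T/N$ and $P/Z(P)\cong T/Z$.

Let $G$ be one of the groups to be counted, with epimorphism $\varphi:H\to T/N$. The group $N/N_0$ embeds in $G^{\ab}$, and $C$ is an injective $\mathbb Z/\ell!\mathbb Z$-module. So the map $N\to C$ extends to a homomorphism $\chi:G\to C$. The homomorphism $G\to P$ given by $(h,x)\mapsto(xN_0)\chi(h,x)^{-1}$ is trivial on $N$. It therefore defines a homomorphism $\psi:H\to P$, which reduces to $\varphi$ modulo $C$.

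The image $Q$ of $\psi$ satisfies $QC=P$, so $Z(Q)\leq Z(P)$. Hence the map $H\to Q/Z(Q)$ induced by $\psi$ determines the map $H\to T/Z$ induced by $\varphi$. For fixed $\ell$ there are only finitely many possibilities for $P$ and $Q$. Choose $\epsilon$ small, and then $B$ large enough for all these $Q$. By~\eqref{eq:few}, at most $2^{\eta n}$ maps $H\to T/Z$ occur when $n$ is large. Finally, two homomorphisms $H\to T/N$ that agree modulo the central subgroup $Z/N$ differ by an element of $\Hom(H,Z/N)$.
\end{proof}

\begin{definition}
A permutation group $L$ of degree $n$ is \emph{$\delta$-heavy} if the $2$-part of $|L^{\ab}|$ exceeds $2^{(1/4+\delta)n}$, or the odd part of $|L^{\ab}|$ exceeds $2^{\delta n}$.
\end{definition}

\begin{lemma}
\label{lem:deficient}
Given $\ell$, there are $\delta>0$ and $B$ such that the following holds. Let $H$ be an $\ell$-bounded group of degree at most $n$ with no $\delta$-heavy subgroup of index at most $B$. Let $Q$ be a $t$-deficient section of $S_t$, where $t\leq\ell$. Then the number of epimorphisms $H\to Q$ is $O_\ell\bigl(2^{\half tn/4-9n/40}\bigr)$.
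\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:abelian} to the set of all epimorphisms, with $\epsilon=\delta$ and with $B$ large enough for all sections of $S_\ell$. At the cost of a factor $2\ell^{\delta n}$, we need only count those $\varphi$ for which $\varphi(L)$ is abelian, where $L$ is a fixed normal subgroup of index at most $B$. At the cost of a bounded factor, we may also fix $A=\varphi(L)$ and the values of $\varphi$ on a transversal for $L$.

Let $A^*$ be the character group of $A$, regarded as a $Q$-module. If $\varphi$ and $\varphi_1$ both fit our choices, they define the same action of $H$ on $A$. So the characters $\lambda$ with $\lambda\varphi=\lambda\varphi_1$ on $L$ form a submodule of $A^*$. Hence $\varphi$ is determined by the linear characters $\lambda\varphi$ of $L$, as $\lambda$ runs over a set of module generators for~$A^*$.

We claim that the $2$-part of $A^*$ needs at most $\half t-1$ module generators. It is enough to generate $V=A^*/2A^*$, which is dual to $\{x\in A:x^2=1\}$. By Lemma~\ref{lem:section}, $\dim V\leq\half t$. If equality holds, then $Q$ acts non-trivially on $V$, because $Q$ is $t$-deficient. Some vector then generates a submodule of dimension at least $2$. This proves the claim.

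The odd part of $A^*$ needs at most $t$ generators. Since $L$ is not $\delta$-heavy, the number of choices for the characters $\lambda\varphi$ is at most
\[
2^{(\half t-1)(1/4+\delta)n+t\delta n}.
\]
It remains to choose $\delta$ with $\delta(2\ell+\log\ell)\leq1/40$.
\end{proof}

\section{A lower bound}
\label{sec:lower}

\begin{theorem}
\label{thm:lower}
The number of standard subgroups of $S_n$ is $(1+O(2^{-n/5}))\,n!\,a_n\,g(n)$. They form $(1+O(2^{-n/5}))\,b_n\,g(n)$ conjugacy classes.
\end{theorem}

For the frame generated by disjoint transpositions, the count of conjugacy classes is the count of inequivalent binary codes, due to Wild~\cite{Wild} and Hou~\cite{Hou}. We too use the orbit-counting lemma.

Recall that the number of $k$-dimensional subspaces of $\F_q^r$ lies between $q^{k(r-k)}$ and $4q^{k(r-k)}$. So $\F_q^r$ has $O(q^{r^2/4})$ subspaces, uniformly in $q$, and $\Gamma_r=\Theta(2^{r^2/4})$. A random subspace $U$ of $\F_2^r$ lies in a given hyperplane with probability $O(2^{-r/2})$, and $\dim U-r/2$ is bounded in probability.

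\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $r=\half n$. A basic group $T$ of degree $t$ has $t!/|\widehat T|$ conjugates in $S_t$. By the exponential formula there are $n!\,a_n$ frames. A standard group determines its frame $D$. The standard groups with frame $D$ correspond to the subspaces of $V=D^{\ab}$ that project onto every summand $T^{\ab}$. All other subspaces lie in one of $O(n)$ hyperplanes. So each frame has
\begin{equation}
\label{eq:perframe}
\bigl(1-O(n2^{-r/2})\bigr)\Gamma_r
\end{equation}
standard groups. This proves the first statement.

Two standard groups with frame $D$ are conjugate precisely when they lie in the same orbit of $W=N_{S_n}(D)/D$. If $D$ has $k_T$ constituents of type $T$, then $W=\prod_T(\widehat T/T)\wr S_{k_T}$. This group acts faithfully on $V$, and the sum of $1/|W|$ over the conjugacy classes of frames is $b_n$. Write $F(\sigma)$ for the number of subspaces of $V$ invariant under $\sigma$. By~\eqref{eq:perframe} and the orbit-counting lemma, it suffices to show that
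\begin{equation}
\label{eq:fix}
\sum_{\sigma\in W\setminus\{1\}}F(\sigma)=O(2^{-n/5}\Gamma_r).
\end{equation}

Let $\tau$ be a polynomial in $\sigma$. An invariant subspace $U$ is determined by $\tau U\leq\tau V$ together with the subspace $U/\tau U$ of $\tau^{-1}(\tau U)/\tau U$. The last space has the same dimension as $\ker\tau$. Taking $\tau=\sigma-1$, of rank $k$ say, we obtain
\[
F(\sigma)\leq\Gamma_k\Gamma_{r-k}=O\bigl(2^{-k(r-k)/2}\Gamma_r\bigr).
\]
Such a $\sigma$ acts non-trivially on at most $2k$ summands of $V$, so there are $n^{O(k)}$ choices for it. The terms with $1\leq k\leq r/2$ thus contribute at most $n^{O(1)}2^{-r/2}\Gamma_r$ to~\eqref{eq:fix}.

Suppose $k>r/2$. Then every irreducible polynomial $f$ over $\F_2$ satisfies $\dim\ker f(\sigma)\leq(r/2)\deg f$. Choose $f$, of degree $d$, so that $\tau=f(\sigma)$ has kernel of dimension $da>0$. Given $\tau U$, the group $U/\tau U$ is a subspace of an $a$-dimensional space over $\F_{2^d}$, and $a\leq r/2$. So there are $O(2^{dar/8})$ choices for it. Repeat the argument with $\tau U$ inside $\tau V$, which has dimension $r-da$ and satisfies the same bounds on kernels. Continuing in this way gives $F(\sigma)\leq2^{r^2/8+O(r)}$. Since $|W|\leq n!$, these terms are negligible, and~\eqref{eq:fix} holds.
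\end{proof}

We shall also need to compare coefficients. If $x_n$ denotes any of $a_n$, $b_n$ and $c_n$, then
\begin{equation}
\label{eq:ratio}
x_{n-t}\leq n^{2t}x_n\quad(1\leq t\leq n),\qquad\text{and so}\qquad x_n\geq n^{-2n}.
\end{equation}
Indeed, differentiating the exponential factor gives $x_{2r-2}\leq2r\,x_{2r}$. Hence $x_{2r}\leq x_{2r+1}\leq x_{2r}+x_{2r-2}\leq(2r+1)x_{2r}$. Together these give $x_{n-1}\leq n^2x_n$.

\section{An upper bound}
\label{sec:upper}

We now show that standard groups account for almost all subgroups. Two published results will be used. The first is due to Lucchini, Menegazzo and Morigi~\cite{LMM}.

\begin{theorem}
\label{thm:LMM}
Let $t\geq2$. Every transitive subgroup of $S_t$ is generated by $O(t/\sqrt{\log t})$ elements, and there are $2^{O(t^2/\sqrt{\log t})}$ such subgroups.
\end{theorem}

The second is due to Mar\'oti~\cite{Maroti}.

\begin{theorem}
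\label{thm:Maroti}
A primitive group of degree $u$ that does not contain $A_u$ has order less than $50u^{\sqrt u}$.
\end{theorem}

They imply that a long orbit can be attached to any group in comparatively few ways.

\begin{lemma}
\label{lem:long}
There is an integer $\ell\geq100$ with the following property. If $\ell<t\leq n$ and $H$ has degree $n-t$, then at most $2^{tn/100}$ groups are subdirect products of $H$ and a transitive subgroup of $S_t$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:LMM}, it suffices to fix a transitive group $T$ and show that there are at most $2^{tn/200}$ subdirect products $G\leq H\times T$ when $t$ is large.

We first construct a normal series of $T$. Take an unrefinable chain of $T$-invariant partitions, with block sizes $1=u_0<u_1<\cdots<u_k=t$. Note that $u_j\geq2u_{j-1}$. Let $K_j$ be the kernel of the action on the $j$th partition. Fix $j\geq1$ and a block $\Omega$ of size $u_j$. Its stabiliser $S$ induces a primitive group $R$ on the blocks of size $u_{j-1}$ inside $\Omega$. For each term $R_i$ of a chief series of $R$, take the set of elements of $K_j$ all of whose $T$-conjugates induce elements of $R_i$. These sets are normal subgroups of $T$, running from $K_{j-1}$ to $K_j$. Call their non-trivial successive quotients the \emph{layers of level $j$}.

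A layer $W$ has an $S$-equivariant homomorphism to a chief factor $V$ of $R$, whose kernel contains no non-trivial $T$-invariant subgroup. So every non-trivial $T$-invariant subgroup of $W$ maps onto $V$, and $W$ is a subdirect product of $t/u_j$ copies of $V$. If $V$ is abelian, then $W$ is a submodule of $\Ind_S^TV$. If $V$ is non-abelian, then $W$ is a direct product of non-abelian simple groups. In that case $W$ is a chief factor of $T$, since two commuting subgroups cannot both map onto $V$. By Theorem~\ref{thm:Maroti}, the group $R$ has $O(u_j^{2/3})$ chief factors, and the product of the orders of the abelian ones is $2^{O(u_j^{2/3})}$.

We determine $G$ one layer at a time, from the top. Let $W=\bar K/K$ be a layer. Suppose the image $\bar G$ of $G$ in $H\times T/\bar K$ is known. We count the possibilities for its image $G_1$ in $H\times T/K$. Note that $G_1\cap W$ is $T$-invariant. Let $u$ be a constant, to be chosen later.

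\emph{Abelian layers with $u_j>u$.} The group $G_1$ is determined by $n$ generators for $G_1\cap W$ and by lifts of $n$ fixed generators of $\bar G$. So there are at most $|W|^{2n}$ choices. The logarithm of the number of choices for all these layers together is
\[
O\Bigl(n\sum_{u_j>u}(t/u_j)u_j^{2/3}\Bigr)=O(tnu^{-1/3}).
\]

\emph{Abelian layers with $u_j\leq u$.} There are $O_u(1)$ such layers, and $|V|\leq u!$. Let $M$ be a non-zero submodule of $\Ind_S^TV$. The group $M\rtimes T$ acts on the disjoint union of the $t/u_j$ summands of the induced module, with $M$ translating each summand by the corresponding coordinate. This action is transitive, since $V$ is irreducible. The permutation group induced is a split extension of $M$ by a quotient of $T$, and the $M$-components of any generating set for it generate $M$ as a module. By Theorem~\ref{thm:LMM}, the module $M$ needs at most $s=O_u(t/\sqrt{\log t})$ generators. The same argument applies to the dual of $V$. So every section of $W$, and the dual of every section, needs at most $s$ module generators.

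There are thus at most $|W|^s$ choices for $G_1\cap W$. Fix one, and put $U=W/(G_1\cap W)$. The number of choices for $G_1$ is now at most the number of $1$-cocycles $\bar G\to U$. Let $J$ be the kernel of the projection $\bar G\to T/\bar K$. It acts trivially on $U$, and it is generated by $n$ elements. A cocycle restricts to a $\bar G$-equivariant homomorphism $J\to U$. This homomorphism is determined by its composites with $s$ generators of the dual of $U$, so there are at most $|V|^{ns}$ choices for it. By Theorem~\ref{thm:LMM}, the cocycle is then determined by its values on $O(t/\sqrt{\log t})$ further elements. As $|W|\leq(u!)^t$, these layers give $2^{O_u(tn/\sqrt{\log t})}$ choices in all.

\emph{Non-abelian layers.} There are $O(t^{2/3})$ of these. There is only one choice for $G_1$ containing $W$. Otherwise $G_1\cap W=1$, and $G_1$ is determined by an epimorphism $\psi:\bar G\to T/K$ that lifts the projection onto $T/\bar K$. Let $Q$ be the group of automorphisms induced by $T$ on $W$. Since $Z(W)=1$, the map $\psi$ is determined by the composite $\bar G\to Q$.

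The kernel of this composite is the centraliser of a chief factor of $\bar G$. By the Jordan--H\"older theorem there are at most $\log n!\leq n^2$ choices for it. Given the kernel, there are at most $|\Aut(Q)|$ choices for the composite. The socle of $Q$ is $W$ and has trivial centraliser, so $|\Aut(Q)|\leq|\Aut(W)|$. As finite simple groups are $2$-generated, $|\Aut(W)|\leq|W|^2t!\leq(t!)^3$. These layers therefore give $2^{O(nt^{2/3}\log t)}$ choices in all.

The logarithm of the total is $O(tnu^{-1/3})+O_u(tn/\sqrt{\log t})$. The lemma follows on choosing first $u$ and then $\ell$ large.
\end{proof}

Next we show that the hypothesis on $H$ in Lemma~\ref{lem:deficient} almost always holds. The proof begins with an increment argument of the kind used for regularity lemmas.

\begin{lemma}
\label{lem:heavy}
Given $\ell$ and $\delta>0$, there is $\eta>0$ such that, for all large $n$, at most $2^{(1/16-\eta)n^2}$ subgroups of $S_n$ are both $\ell$-bounded and $\delta$-heavy.
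\end{lemma}
\begin{proof}
Put $\eta=\frac13\min\{\delta^2/4,\delta/120\}$. Take $\epsilon$ and $B$ from Lemma~\ref{lem:stable}, and put $\epsilon_1=\epsilon/\log(2\ell)$. Implied constants in this proof depend on $\ell$ and $\delta$.

Let $G\leq\Sym(X)$ be $\ell$-bounded and $\delta$-heavy. Choose $G$-invariant sets $\emptyset=X_0\subset X_1\subset\cdots\subset X_q=X$ with $q=O(1)$ and $|X_{j+1}\setminus X_j|\leq\epsilon_1n$. For $M\leq G$ define
\[
h_j(M)=\log|(M^{X_j})^{\ab}|.
\]
Then $0\leq h_j(M)\leq n\log\ell$. If $L$ has index at most $B$ in $M$, then $h_j(L)\geq h_j(M)-\log B$ for all $j$.

Start with $M=G$. Whenever $M$ has a subgroup $L$ of index at most $B$ with $h_j(L)>h_j(M)+\epsilon_1n$ for some $j$, replace $M$ by $L$. Each replacement increases $\sum_jh_j(M)$ by at least $\epsilon_1n/2$, so the process stops after $O(1)$ steps. The final group $M$ has index $O(1)$ in $G$. Hence $M$ is $(\delta/2)$-heavy, and $G$ is generated by $M$ and $O(1)$ further permutations. So each $M$ arises from $2^{O(n\log n)}$ groups $G$.

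Let $Y$ be an $M$-invariant set with $X_j\subseteq Y\subseteq X_{j+1}$, and let $L$ have index at most $B$ in $M$. The kernel of $L^Y\to L^{X_j}$ has order at most $\ell^{\epsilon_1n}$, so
\[
|(L^Y)^{\ab}|\leq\ell^{\epsilon_1n}2^{h_j(L)}\leq(2\ell)^{\epsilon_1n}2^{h_j(M)}\leq2^{\epsilon n}|(M^Y)^{\ab}|.
\]
We may therefore order the orbits $\Delta_1,\Delta_2,\ldots$ of $M$ so that all the groups $M_i=M^{\Delta_1\cup\cdots\cup\Delta_i}$ satisfy~\eqref{eq:stable}.

We now count the groups $M$. Each $M_i$ is a subdirect product of $M_{i-1}$ and $T_i=M^{\Delta_i}$, where $M_0=1$. Put $N_i=M_i\cap T_i$ and $N_{0,i}=M_i'\cap T_i$, and let $Z_i/N_{0,i}$ be the centre of $T_i/N_{0,i}$. There are $2^{O(n\log n)}$ choices for the sequence of tuples $(\Delta_i,T_i,N_i,N_{0,i})$. Fix one, and write
\[
\prod_i|Z_i:N_i|=\prod_pp^{x_p},\qquad\prod_i|N_i:N_{0,i}|=\prod_pp^{y_p}.
\]
Applying Lemma~\ref{lem:section} to each $Z_i/N_{0,i}$ gives $\sum_pp(x_p+y_p)\leq n$.

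By~\eqref{eq:ab}, we have $|M^{\ab}|=\prod_pp^{y_p}$, and each $|M_i^{\ab}|$ divides this number. So the Sylow $p$-subgroup of $M_i^{\ab}$ is generated by $y_p$ elements. Choose $M_1,M_2,\ldots$ in turn. By Lemma~\ref{lem:stable}, the number of possibilities for $M$ is at most $2^{\eta n^2}\prod_pp^{x_py_p}$.

Put $w=\sum_{p>2}p(x_p+y_p)$. Then $x_2+y_2\leq(n-w)/2$. Also $x_py_p\leq(x_p+y_p)^2/4$, and $(\log p)/(4p^2)\leq1/22$ for odd $p$. Hence
\begin{align*}
\sum_px_py_p\log p
&\leq\frac{(n-w)^2}{16}-\Bigl(y_2-\frac{n-w}{4}\Bigr)^2+\frac{w^2}{22}\\
&\leq\frac{n^2}{16}-\Bigl(y_2-\frac{n-w}{4}\Bigr)^2-\frac{wn}{60}.
\end{align*}
Since $M$ is $(\delta/2)$-heavy, either $y_2>(1/4+\delta/2)n$ or $w>\delta n/2$. So the last expression is at most $(1/16-3\eta)n^2$. The number of groups $G$ is therefore at most $2^{(1/16-2\eta)n^2+O(n\log n)}$.
\end{proof}

From now on, $\ell$ is the constant of Lemma~\ref{lem:long}.

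\begin{definition}
A permutation group is \emph{pruned} as follows. If it has an orbit of length greater than $\ell$, delete one such orbit. Otherwise, if it has a deficient set of size at most $\ell$, delete one such set. In either case, pass to the group induced on the remaining points. A \emph{core} of $G$ is a group obtained by pruning $G$ until no further step is possible. A core may have degree $0$.
\end{definition}

\begin{lemma}
\label{lem:core}
A core is standard. On the union of any two of its orbits, it induces the direct product of the two constituents.
\end{lemma}
\begin{proof}
Let $H$ be a core. No orbit is deficient. By Lemma~\ref{lem:basic}, every constituent $T$ is basic, and $H$ contains the copy of $T'$ supported on the corresponding orbit.

Take two orbits, with lengths $t_1,t_2$, constituents $T_1,T_2$ and union $\Delta$. The link of $\Delta$ is a quotient of $H^\Delta/(T_1'\times T_2')$, which is a subgroup of $T_1^{\ab}\times T_2^{\ab}$. The last group has order $2^{\half{t_1}+\half{t_2}}$. But $|\Delta|\leq16$, so $\Delta$ is not deficient, and its link has order at least $2^{\half{(t_1+t_2)}}$. Hence $t_1$ and $t_2$ are not both odd, and $H^\Delta=T_1\times T_2$.
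\end{proof}

\begin{theorem}
\label{thm:upper}
There is a constant $\kappa>0$ such that, whenever $n=|X|$ is large, there is a set $\mathcal E$ of at most $2^{-\kappa n^2}g(n)$ subgroups of $\Sym(X)$ with the following property. If $Y\subset X$ has size $n-t<n$ and $H\leq\Sym(Y)$, then at most
\[
\frac{g(n)}{g(n-t)}\,2^{-n/5-\kappa nt}
\]
subgroups of $\Sym(X)$ outside $\mathcal E$ have $H$ as a core.
\end{theorem}
\begin{proof}
Take $\delta$ and $B$ from Lemma~\ref{lem:deficient}. Call a group \emph{bad} if it is $\ell$-bounded and has a $\delta$-heavy subgroup of index at most $B$. A bad group is generated by that subgroup and at most $\log B$ further elements. By Lemma~\ref{lem:heavy}, there is $\eta>0$ such that $S_m$ has $O(2^{-\eta m^2}g(m))$ bad subgroups.

Consider a single pruning step, which deletes a given set of $s$ points from a group of degree $m$ and leaves a given group $H_1$. Put $\mu=1/(40\ell)$. We claim that, unless $s\leq\ell$ and $H_1$ is bad, the number of possibilities for the original group is
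\begin{equation}
\label{eq:step}
O\Bigl(\frac{g(m)}{g(m-s)}\,2^{-m/5-\mu ms}\Bigr).
\end{equation}
If $s>\ell$, then $g(m)/g(m-s)$ is at least a constant times $2^{(s-1)(m-1)/16}\geq2^{sm/20}$, and the claim follows from Lemma~\ref{lem:long}. If $s\leq\ell$, then $g(m)/g(m-s)$ is at least a constant times $2^{\half sm/4}$. There are $O(1)$ choices for $T$ and $N$ in Goursat's lemma, and the claim follows from Lemma~\ref{lem:deficient}. In the excluded case there are $2^{O(m)}$ possibilities, since $H_1$ is generated by $m$ elements. So~\eqref{eq:step} then holds with an extra factor $2^{O(m)}$.

Now consider a sequence of steps that starts in degree $n$ and deletes $t\geq1$ points in all. Suppose the $i$th step deletes $s_i$ points from a group of degree $m_i$. Then $m_1=n$ and
\[
\sum_im_is_i\geq\frac12\sum_i\bigl(m_i^2-(m_i-s_i)^2\bigr)=\frac{n^2-(n-t)^2}{2}\geq\frac{nt}{2}.
\]
Given the set of remaining points, there are at most $n^t$ choices for the sequence of deleted sets. Multiply the bounds~\eqref{eq:step}. We find that, for some constant $C$, at most
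\begin{equation}
\label{eq:sequence}
(Cn)^t\,\frac{g(n)}{g(n-t)}\,2^{-n/5-\mu nt/2}
\end{equation}
groups can be pruned to a given group of degree $n-t$ without any step leaving a bad group. If the last step alone may leave a bad group, the same bound holds with an extra factor $2^{O(n)}$.

Let $\mathcal E$ be the set of groups that can be pruned, in one or more steps, to a bad group. Stopping at the first step that leaves a bad group gives
\[
|\mathcal E|\leq2^{O(n\log n)}g(n)\sum_{t=1}^n2^{-\eta(n-t)^2-\mu nt/2}\leq2^{-\kappa n^2}g(n),
\]
provided $\kappa$ is small and $n$ is large. Groups outside $\mathcal E$ are covered by~\eqref{eq:sequence}, which gives the stated bound when $\kappa<\mu/2$ and $n$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:lower}, we need only bound the number of non-standard groups and their conjugacy classes. By~\eqref{eq:ratio}, the set $\mathcal E$ is negligible in both counts. By Lemma~\ref{lem:core}, a non-standard group has a standard core of degree $n-t$ for some $t\geq1$. So the number of non-standard groups outside $\mathcal E$ is at most
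\[
\sum_{t=1}^n\binom nt(n-t)!\,a_{n-t}\,g(n)\,2^{-n/5-\kappa nt}
\leq n!\,a_n\,g(n)\,2^{-n/5}\sum_{t\geq1}\bigl(n^22^{-\kappa n}\bigr)^t.
\]
The last sum tends to $0$.

For conjugacy classes, we may conjugate so that the core belongs to a fixed set of representatives for the classes of standard subgroups of $S_{n-t}$. By Theorem~\ref{thm:lower} there are $O(b_{n-t}g(n-t))$ of these. So the number of classes of non-standard groups that do not meet $\mathcal E$ is
\[
O\Bigl(\sum_{t=1}^nb_{n-t}\,g(n)\,2^{-n/5-\kappa nt}\Bigr)=O\bigl(b_n\,g(n)\,2^{-n/5}\bigr).\qedhere
\]
\end{proof}

\section{Random subgroups and operator groups}
\label{sec:applications}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
By Theorem~\ref{thm:main} and~\eqref{eq:perframe}, we may generate $G$ by choosing a uniform frame $D$ and then a uniform subspace $G/D'$ of $D^{\ab}$. This changes probabilities by $O(2^{-n/5})$. For odd $n$ we have $a_n=a_{2r}+a_{2r-2}/6$, where the two terms count frames with a fixed point and frames with a constituent $S_3$. In all cases the even orbits of $D$ cover $2s$ points, with $s\in\{r,r-1\}$.

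Let $K_1,K_2,K_3,K_4$ be independent Poisson variables with means $\nu/2$, $\nu^2/24$, $\nu^2/8$ and $\nu^4/384=n/8$. Put $Y=K_1+2K_2+2K_3$. Then
\[
\Pr(Y+4K_4=s)=a_{2s}\,\nu^s\exp(-\nu/2-\nu^2/6-n/8).
\]
Conditional on this event, $K_1,\ldots,K_4$ are distributed as the numbers of constituents $C_2$, $V_4$, $D_8$ and $E$ in a uniform frame of degree $2s$.

With probability tending to $1$ we have $|Y-\nu^2/3|\leq\nu^{3/2}$. For $y$ in this range with $y\equiv s\pmod4$, Stirling's formula gives, uniformly,
\begin{equation}
\label{eq:local}
\Pr(4K_4=s-y)\sim e^{-4/3}(\pi n/4)^{-1/2}.
\end{equation}
For every $y$, this probability is $O(n^{-1/2})$. Since $K_1$ is asymptotically uniform modulo $4$, we obtain
\[
a_{2s}\sim\frac{\nu^{-s}}{\sqrt{4\pi n}}\exp\Bigl(\frac n8+\frac{\nu^2}6+\frac\nu2-\frac43\Bigr).
\]
The product formula for Gaussian coefficients gives $\Gamma_r\sim\theta_r2^{r^2/4}$, and (i) follows. We also see that $a_{2r}/a_n\sim6/\nu$ for odd $n$. A standard group is a $2$-group unless it has a constituent $S_3$, in which case it is not nilpotent. This proves (iii).

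By~\eqref{eq:local}, conditioning $(K_1,K_2,K_3)$ on $Y+4K_4=s$ is the same, up to $o(1)$ in total variation, as conditioning on $Y\equiv s\pmod4$. Whatever the values of $K_2$ and $K_3$, the latter event has probability $1/4+o(1)$. So after conditioning, $K_2$ and $K_3$ are still asymptotically independent Poisson variables, and $K_1=\nu/2+o(\nu)$ in probability. Up to a term that is bounded in probability, $\log|G|$ equals $n/4+K_3+K_4$, and hence equals
\[
\frac{3n}8+\frac{K_3-K_2}2-\frac{K_1}4.
\]
The middle term is asymptotically normal, with mean and variance both $\nu^2/24$. This proves (ii).
\end{proof}

For operator groups we use Blackburn's description~\cite[Section~2]{Blackburn}, which extends work of Joyce and of Ryder.

\begin{theorem}
\label{thm:Blackburn}
Let $G\leq\Sym(X)$ have orbits $\Delta_i$, with representatives $\alpha_i$. Then $G$ is the operator group of a rack on $X$ if and only if there are elements $\pi_i\in C_G(G_{\alpha_i})$ whose conjugates generate $G$. If moreover $\pi_i\in G_{\alpha_i}$ and $\pi_i^2=1$ for all $i$, then $G$ is the operator group of a kei.
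\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:operator}]
Call an orbit \emph{extraspecial} if its constituent is $D_8$ or $E$. There are $n!\,c_n$ frames with no extraspecial orbit. It suffices to prove the upper bound for racks and the lower bound for kei.

Let $G$ be the operator group of a rack, with elements $\pi_i$ as in Theorem~\ref{thm:Blackburn}. Let $G^Y$ be a core, where $|Y|=n-t$. We claim that $Y$ contains at most $t$ extraspecial orbits.

Let $\Delta_i\subseteq Y$ be extraspecial, with constituent $T$. The conjugates of $\pi_i$ induce elements of the proper normal subgroup $T_{\alpha_i}Z(T)$. So some $\pi_j$ with $j\neq i$ induces a non-central element of $T$. The orbit $\Delta_j$ lies outside $Y$, since otherwise $G_{\alpha_j}$ would induce all of $T$ by Lemma~\ref{lem:core}.

Now fix $j$, and suppose that $\pi_j$ is non-central on $k$ extraspecial orbits in $Y$. Restricting $x\mapsto[\pi_j,x]$ to these orbits gives $k$ non-trivial homomorphisms $G\to C_2$. They are distinct by Lemma~\ref{lem:core}, so their common kernel has index greater than $k$. This kernel contains $G_{\alpha_j}$, and hence $k<|\Delta_j|$. Summing over the orbits $\Delta_j$ outside $Y$ proves the claim.

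By~\eqref{eq:ratio}, the number of frames on $Y$ with at most $t$ extraspecial orbits is
\[
(n-t)!\sum_{i+j\leq t}\frac{c_{n-t-4i-8j}}{8^i\,384^j\,i!\,j!}\leq2\,(n-t)!\,n^{18t}c_n,
\]
where terms with negative index are zero. By Theorem~\ref{thm:upper}, the number of operator groups with $t\geq1$ is at most
\[
|\mathcal E|+2\,n!\,c_n\,g(n)\sum_{t\geq1}n^{18t}2^{-n/5-\kappa nt}=o\bigl(n!\,c_n\,g(n)\bigr).
\]
Those with $t=0$ are standard and have no extraspecial orbit, so there are at most $n!\,c_n\,g(n)$ of them. This is the upper bound.

For the lower bound, choose uniformly a frame $D$ with no extraspecial orbit, and then a uniform subspace $U=G/D'$ of $D^{\ab}$. Suppose $D$ has $k_1$ orbits of length $2$ and $k_2$ of length $4$. Changing $(k_1,k_2)$ to $(k_1+2,k_2-1)$ multiplies the number of frames by $6k_2/((k_1+1)(k_1+2))$. For fixed $k_1$ this tends to infinity, so $k_1\to\infty$ in probability. Also $k_1+k_2=n/4+k_1/2+O(1)$. Hence, with probability tending to $1$,
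\begin{itemize}
\item[(a)] $k_1+k_2>\dim U$, and
\item[(b)] $G$ induces the full direct product on any three orbits of $D$.
\end{itemize}
For (b), note that it fails only if $U$ lies in one of $O(n^3)$ hyperplanes. So there are $(1-o(1))\,n!\,c_n\,g(n)$ standard groups satisfying (a) and (b). We show that each is the operator group of a kei.

Let $A$ be the subgroup of $G$ acting trivially on the odd orbit, with $A=G$ if there is none. Then $A$ is elementary abelian and central, and $\dim A\leq\dim U$. For each even orbit $\Delta_i$, let $A_i$ be the kernel of $A$ on $\Delta_i$. By (b), we have $A_iA_j=A$ whenever $i\neq j$.

Choose elements $\pi_i\in A_i$ one at a time, each outside the span of the earlier ones. While this span is smaller than $A$, at least two indices $i,j$ remain unused, by (a). One of $A_i$ and $A_j$ is not contained in the span, so the process can continue. Once $A$ is spanned, set $\pi_i=1$ for the unused even orbits, and for the fixed point if there is one. If there is an orbit $\Delta_i$ of length $3$, let $\pi_i\in G$ induce the transposition of $\Delta_i$ fixing $\alpha_i$. In this case $G_{\alpha_i}$ is an elementary abelian $2$-group containing $\pi_i$, and $G/A\cong S_3$.

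Each $\pi_i$ now lies in the centre of $G_{\alpha_i}$ and satisfies $\pi_i^2=1$, and the conjugates of the $\pi_i$ generate $G$. By Theorem~\ref{thm:Blackburn}, the group $G$ is the operator group of a kei.
\end{proof}

\end{document}
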